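\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Inf}{\mathsf{Inf}}
\newcommand{\sym}{\mathfrak S}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\IP}{\mathbb P}
\newcommand{\Ik}{\mathsf k}
\newcommand{\reg}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
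\newtheorem{defin}[theorem]{Definition}

\begin{document}
\title{Symmetric quotient stacks and their semiorthogonal components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the categories that occur as semiorthogonal components of the Hilbert schemes of points on the projective plane. They are exactly the smooth and proper dg categories that are defined over $\Qb$ and whose diagonal decomposes in K-theory. In particular, the Hilbert scheme of $n$ points on the plane contains a phantom for all large $n$. The embeddings are built from Heisenberg functors, and they exist for the symmetric quotient stacks of every smooth projective variety with a suitable exceptional pair.
\end{abstract}
\maketitle

\section{Introduction}
By the work of Nakajima \cite{Nak} and Grojnowski \cite{Groj}, a Heisenberg algebra freely generates the cohomology of all the Hilbert schemes $S^{[n]}$ of points on a surface from the cohomology of $S$. Building on \cite{CL}, Krug \cite{Kr1} constructed Heisenberg functors between the derived categories of the symmetric quotient stacks $[X^n/\sym_n]$ of an arbitrary smooth projective variety; see \cite{GKL} for the extension to dg categories. For a surface, the derived McKay correspondence $\D(S^{[n]})\cong\D_{\sym_n}(S^n)$ of \cite{BKR,Hai} carries these functors over to the Hilbert schemes.

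It is natural to ask what the resulting categorical Fock space is made of. Semiorthogonal decompositions of $\D(X)$ induce decompositions of $\D_{\sym_n}(X^n)$; see \cite{KS,Kos}. For example, $(\IP^2)^{[n]}$ has a full exceptional collection. Recently, Krug \cite{Kr2} found further components: projective spaces, starting from a strong exceptional pair, and moduli spaces of sheaves, for example on del Pezzo surfaces. For the plane itself, Pirozhkov \cite{Pir} proved that all components are generated by exceptional collections. In particular, $\D(\IP^2)$ contains no \textit{phantom}, that is, no non-zero admissible subcategory with vanishing Grothendieck group and Hochschild homology. Phantoms were first found in \cite{GO,BBKS}, and on a rational surface by Krah \cite{Krah}; see \cite{MXY,LS} for recent examples. The quasi-phantoms on Hilbert schemes in \cite{Kos} are induced by quasi-phantoms on the surface.

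In this paper, we find all categories that are components of $\D((\IP^2)^{[n]})$ for some $n$. There are two necessary conditions, one arithmetic and one K-theoretic, and we show that together they are sufficient. Orlov \cite{Orl} realised every exceptional collection on a variety constructed for the purpose, and on surfaces there are obstructions \cite{BR}. Here, one sequence of varieties serves for all collections over $\Qb$.

\subsection{Conditions on categories and varieties}\label{conditions}
Let $\cA$ be a smooth and proper dg category over $\C$. We say that $\cA$ is \textit{defined over $\Qb$} if it is the base change of a smooth and proper category over $\Qb$. We say that $\cA$ has \textit{decomposable diagonal} if the class of the diagonal bimodule lies in the image of
\[
\K_0(\cA^{\mathrm{op}})\otimes\K_0(\cA)\to\K_0(\cA^{\mathrm{op}}\otimes\cA)\,.
\]
All Grothendieck groups have integral coefficients. For $\cA=\D(Y)$, the condition reads $[\reg_\Delta]=\sum\pm[A_i\boxtimes B_i]$ in $\K_0(Y\times Y)$. It holds if $Y$ has a cellular decomposition. It is an integral version of the K\"unneth condition under which \cite[Sect.\ 3.1]{Kr1} identifies the K-theory of the stacks $[Y^n/\sym_n]$ with the Fock space.

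\begin{defin}
An exceptional pair $(E,F)$ is \textit{pure} if $\Hom^*(E,F)$ is non-zero and concentrated in degrees of one parity.
\end{defin}

The pair $(\reg,\reg(1))$ on a projective space is pure, and so is the pair $(\reg,\reg(f))$ on a Hirzebruch surface with fibre $f$. By pull-back, every rational surface has a pure pair that is part of a full exceptional collection. Every non-minimal surface with $p_g=q=0$ has the pure pair $(\reg_C(-1),\reg)$, where $C$ is a $(-1)$-curve.

\subsection{Construction and results}\label{results}
\begin{theorem}\label{main}
Let $X$ be a smooth projective variety such that $\D(X)$ contains a pure exceptional pair. Let $\cA$ be a smooth and proper category that is defined over $\Qb$ and has decomposable diagonal. Then $\cA$ embeds into $\D_{\sym_n}(X^n)$ for all sufficiently large $n$.
\end{theorem}

\begin{theorem}\label{class}
Let $S$ be a smooth projective rational surface defined over $\Qb$, for example $S=\IP^2$. For a smooth and proper category $\cA$, the following are equivalent:
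\begin{enumerate}
\item $\cA$ embeds into $\D(S^{[n]})$ for some $n$.
\item $\cA$ embeds into $\D(S^{[n]})$ for all sufficiently large $n$.
\item $\cA$ is defined over $\Qb$ and has decomposable diagonal.
\end{enumerate}
\end{theorem}

In particular, the answer does not depend on $S$.

\begin{cor}\label{varieties}
Let $Y$ be a smooth projective variety defined over $\Qb$. Then $\D(Y)$ embeds into $\D((\IP^2)^{[n]})$ for some $n$ if and only if $[\reg_\Delta]=\sum\pm[A_i\boxtimes B_i]$ for some $A_i,B_i\in\D(Y)$. A variety with ample or anti-ample canonical bundle that is not defined over $\Qb$ admits no such embedding.
\end{cor}

\begin{cor}\label{phantom}
If $\D(X)$ contains a pure exceptional pair, then $\D_{\sym_n}(X^n)$ contains a phantom for all large $n$. For every rational surface $S$ and all large $n$, the Hilbert scheme $S^{[n]}$ has an exceptional collection of length $\operatorname{rk}\K_0(S^{[n]})$ which is not full.
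\end{cor}

Unlike the embeddings of \cite{Kr2}, ours require very large $n$, and we give no numerical bound.

For the construction, we use the creation functors of \cite{Kr1},
\[
P^{(m)}_\beta\colon\D_{\sym_{\ell}}(X^{\ell})\to\D_{\sym_{m+\ell}}(X^{m+\ell})\quad,\quad A\mapsto\Inf_{\sym_m\times\sym_{\ell}}^{\sym_{m+\ell}}\bigl(\beta^{\boxtimes m}\boxtimes A\bigr)\,,
\]
where $\beta\in\D(X)$ and $\Inf$ is the adjoint of the restriction functor. Let $(E,F)$ be a pure pair. Shifting $F$, we can assume that $V:=\Hom^*(E,F)$ lives in even degrees. Fix $n$. For $0\le a\le n$, we apply creation functors to the vacuum $\C\in\D(\mathrm{point})$ and set
\begin{equation}\label{Gdef}
G_a:=\bigl(P^{(1)}_E\bigr)^a\,P^{(n-a)}_F(\C)\ \in\ \D_{\sym_n}(X^n)\,.
\end{equation}
The group $\sym_a$ acts on $G_a$, so every partition $\lambda$ of $a$ gives a direct summand $T_\lambda$ of $G_a$.

\begin{lemma}\label{skew}
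If $\mu\not\subset\lambda$, then $\Hom^*(T_\lambda,T_\mu)=0$. If $\mu\subset\lambda$, then $\Hom^*(T_\lambda,T_\mu)$ is the skew Schur functor $S_{\lambda/\mu}V$. For $\nu\subset\mu\subset\lambda$, the composition
\[
\Hom^*(T_\lambda,T_\mu)\otimes\Hom^*(T_\mu,T_\nu)\to\Hom^*(T_\lambda,T_\nu)
\]
is surjective.
\end{lemma}

The same skew Schur functors appear in Kapranov's collections on Grassmannians \cite{Kap}. The objects $T_\lambda$ behave like the free modules over a twisted commutative algebra studied in \cite{SS}. What we exploit is that columns of the full height $\dim V$ are allowed here.

For a finite poset $\Pi$ and a field $\Ik$, let $\D_\Ik(\Pi)$ be the bounded derived category of functors from $\Pi$ to finite-dimensional $\Ik$-vector spaces.

\begin{prop}\label{cube}
Let $r=\dim V$ and let $\Pi$ be a poset with $k$ elements. For every $n\ge rk(k+1)/2$, suitable shifts of $k$ of the objects $T_\lambda$ generate a subcategory of $\D_{\sym_n}(X^n)$ which is equivalent to $\D_\C(\Pi)$.
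\end{prop}

We call an embedding \textit{extendable} if the orthogonal complement of its image is generated by an exceptional collection.

\begin{prop}\label{posets}
Let $\Ik=\Q$ or $\Ik=\Qb$. Every proper category over $\Ik$ with a full exceptional collection embeds into $\D_\Ik(\Pi)$ for some finite poset $\Pi$. For $\Ik=\Q$, the embedding can be chosen to be extendable.
\end{prop}

We do not know a reference for Proposition \ref{posets}, so we give a full proof. The passage from exceptional collections to decomposable diagonals is a theorem of Efimov \cite{Efi}. The necessity of the arithmetic condition comes from the rigidity theorem of Belmans, Okawa, and Ricolfi \cite{BOR}. Both are stated in Section \ref{mainproof}. Corollary \ref{phantom} uses neither of them.

\subsection{Conclusion}
The Hilbert schemes contain so much more than the surface for the following reason.
\begin{enumerate}
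\item The Heisenberg functors produce exceptional objects indexed by Young diagrams, with skew Schur functors of $V$ as morphism spaces.
\item Removing a column of height $\dim V$ gives a one-dimensional morphism space. A large diagram has many such columns which can be removed independently. Hence, Boolean lattices, and with them all finite posets, appear.
\item Finite posets model finite cell complexes, and in the stable range every complex over $\Q$ is realised by cells.
\end{enumerate}

\subsection{Organisation of the paper}
Lemma \ref{skew} and Proposition \ref{cube} are proved in Sections \ref{skewproof} and \ref{cubeproof}. Section \ref{gluing} collects facts on gluing. Proposition \ref{posets} occupies Sections \ref{cells} to \ref{algebraic}. We deduce the theorems in Section \ref{mainproof} and the corollaries in Section \ref{corproof}. Section \ref{further} contains a counterexample without pure pairs, an application to the Galois action, and open problems.

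\smallskip
\noindent\textbf{Conventions.}
The ground field is $\C$ unless stated otherwise, and $\D(X):=\D^b(\operatorname{Coh}X)$. A \textit{category} is an idempotent complete pretriangulated dg category, considered up to quasi-equivalence. An \textit{embedding} is a quasi-functor which is fully faithful on homotopy categories. The image of an embedding between smooth and proper categories is admissible. In a decomposition $\langle\cA,\cB\rangle$ we have $\Hom^*(\cB,\cA)=0$. We write $[a]=\{1,\dots,a\}$.

\section{Proofs}
\subsection{Proof of Lemma \ref{skew}}\label{skewproof}
For an injection $u\colon[a]\to[n]$, let $Z_u\in\D(X^n)$ be the box product with the factor $E$ in the positions $u([a])$ and the factor $F$ in all other positions. Unwinding \eqref{Gdef} gives
\[
G_a\cong\Inf_{\sym_{n-a}}^{\sym_n}\bigl(E^{\boxtimes a}\boxtimes F^{\boxtimes n-a}\bigr)\cong\bigoplus_{u}Z_u\,,
\]
where $\sym_n$ permutes the summands. All morphisms between $E$ and $F$ have even degree, so no Koszul signs occur below.

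Let $b\le a$ and $c=a-b$. Let $\sym_c\subset\sym_a$ permute the last $c$ letters. For $\sigma\in\sym_a$ and $v=v_1\otimes\dots\otimes v_c\in V^{\otimes c}$, we define an equivariant morphism $G_a\to G_b$ as follows. It maps $Z_u$ to $Z_{u\sigma|_{[b]}}$, by $v_i\colon E\to F$ in position $u\sigma(b+i)$ and by the identity elsewhere. This gives a map
\begin{equation}\label{HomG}
\C[\sym_a]\otimes_{\C[\sym_c]}V^{\otimes c}\to\Hom^*(G_a,G_b)\,.
\end{equation}
We claim that \eqref{HomG} is an isomorphism, and that $\Hom^*(G_a,G_b)=0$ for $b>a$. Let $u_0\colon[a]\to[n]$ be the inclusion. By adjunction,
\[
\Hom^*(G_a,G_b)\cong\Bigl(\bigoplus_{u\colon[b]\hookrightarrow[n]}\Hom^*(Z_{u_0},Z_u)\Bigr)^{\sym_{n-a}}\,.
\]
As $\Hom^*(F,E)=0$, the K\"unneth formula shows that only those $u$ with $u([b])\subset[a]$ contribute. Each of them contributes one factor $V$ for every element of $[a]\setminus u([b])$. The group $\sym_{n-a}$ fixes such a $u$ and acts trivially on its contribution, since it only permutes copies of $\mathrm{id}_F$. This proves the claim. The dimension of this space also follows from the Heisenberg relations \cite[Thm.\ 1.4]{Kr1}, but we need the composition law as well. By construction, it is
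\begin{equation}\label{comp}
(\tau\otimes w)\circ(\sigma\otimes v)=\sigma\tau\otimes(w\otimes v)\quad\text{for $\sigma\in\sym_a$ and $\tau\in\sym_b\subset\sym_a$.}
\end{equation}

For each partition $\lambda$ of $a$, fix a standard tableau $t_\lambda$ of shape $\lambda$. Let $\varepsilon_\lambda\in\C[\sym_a]$ be the corresponding primitive idempotent of Young's seminormal form. We define $T_\lambda$ as the image of $\varepsilon_\lambda$ acting on $G_a$. We recall the following facts; see \cite{OV} and \cite[Sect.\ I.5, I.7]{Mac}. The irreducible right module $U_\lambda:=\varepsilon_\lambda\C[\sym_a]$ has a basis $(y_t)$ indexed by the standard tableaux of shape $\lambda$.
\begin{itemize}
\item Let $\mu$ be a partition of $b\le a$. Then $U_{\lambda/\mu}:=U_\lambda\varepsilon_\mu$ is spanned by the $y_t$ such that $t$ extends $t_\mu$. It vanishes unless $\mu\subset\lambda$. In that case, it is the representation of $\sym_c$ whose Frobenius characteristic is the skew Schur function $s_{\lambda/\mu}$.
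\item If exchanging $i$ and $i+1$ in $t$ gives a standard tableau $t'$, then $y_t\cdot(i,i+1)=\alpha y_t+\beta y_{t'}$ with $\beta\ne0$.
\end{itemize}
By \eqref{HomG} and \eqref{comp}, we get
\[
\Hom^*(T_\lambda,T_\mu)\cong U_{\lambda/\mu}\otimes_{\C[\sym_c]}V^{\otimes c}=S_{\lambda/\mu}V\,,
\]
which proves the first two assertions.

Now let $\nu\subset\mu\subset\lambda$ and $c'=|\lambda|-|\nu|$. By \eqref{comp}, the image of the composition in $U_{\lambda/\nu}\otimes_{\C[\sym_{c'}]}V^{\otimes c'}$ is spanned by the tensors $y\otimes v$, where $v\in V^{\otimes c'}$ is arbitrary and
\[
y\in U_\lambda\,\varepsilon_\mu\,\C[\sym_b]\,\varepsilon_\nu=U_\lambda\,z_\mu\,\varepsilon_\nu\,.
\]
Here, $z_\mu\in\C[\sym_b]$ is the central idempotent of $\mu$. The space on the right contains $y_t$ for every $t$ which extends $t_\nu$ and whose first $b$ entries fill $\mu$. Such a $t$ exists. Any two standard tableaux of shape $\lambda/\nu$ are connected by exchanges of consecutive entries through standard tableaux. Hence, by the second fact above, $y_t$ generates $U_{\lambda/\nu}$ over $\C[\sym_{c'}]$. Thus, the composition is surjective.

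\subsection{Proof of Proposition \ref{cube}}\label{cubeproof}
For $I\subset[k]$, let $\lambda^I$ be the partition which consists of $k$ consecutive blocks of $r$ rows each. The rows of the $i$-th block have length $k+1-i$ if $i\notin I$, and length $k-i$ if $i\in I$. We have $|\lambda^I|\le rk(k+1)/2\le n$, so $T_{\lambda^I}$ is defined. Moreover, $\lambda^J\subset\lambda^I$ if and only if $I\subset J$.

For $I\subset J$, the skew diagram $\lambda^I/\lambda^J$ consists of $|J\setminus I|$ columns of height $r$, no two of which share a row or a column. Therefore,
\[
S_{\lambda^I/\lambda^J}V\cong(\wedge^rV)^{\otimes|J\setminus I|}\,.
\]
The space $\wedge^rV$ is one-dimensional; let $\delta$ be its degree. Set $T_I:=T_{\lambda^I}[\delta|I|]$. By Lemma \ref{skew},
\[
\Hom^*(T_I,T_J)\cong\begin{cases}\C[0]&\text{if $I\subset J$,}\\0&\text{otherwise,}\end{cases}
\]
and a composition of non-zero morphisms between these objects is non-zero. Choose non-zero morphisms $g_I\colon T_\emptyset\to T_I$. For $I\subset J$, there is a unique $g_{I,J}\colon T_I\to T_J$ with $g_{I,J}\circ g_I=g_J$. Uniqueness gives $g_{J,L}\circ g_{I,J}=g_{I,L}$. So the $T_I$ form a strong exceptional collection whose endomorphism algebra is the incidence algebra of the Boolean lattice.

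For an up-set $R\subset\Pi$, let $\Ik_R$ be the functor which is constant with value $\Ik$ on $R$ and zero elsewhere. The indecomposable projective functors are the $\Ik_{\ge p}$, and $\Hom(\Ik_{\ge p},N)=N(p)$. Identify the set $\Pi$ with $[k]$ and put $I(p):=\{q\mid q\ge p\}$. Then
\[
\Hom(\C_{\ge p},\C_{\ge q})\ne0\iff q\le p\iff I(p)\subset I(q)\,.
\]
Hence, the strong exceptional collections $(T_{I(p)})_{p}$ and $(\C_{\ge p})_p$ have isomorphic endomorphism algebras. Their derived endomorphism algebras are concentrated in degree zero, hence formal. So they generate equivalent categories.

\subsection{Basic facts about gluing}\label{gluing}
We refer to \cite[Sect.\ 4]{KL} and \cite[Sect.\ 3]{Orl} for details. Let $\cC$ be a smooth and proper category over $\Ik$, and let $M\in\cC$. We add to $\cC$ an object $e$ with morphism complexes
\[
\Hom(e,e)=\Ik\quad,\quad\Hom(e,N)=\Hom(M,N)\quad,\quad\Hom(N,e)=0\quad\text{for $N\in\cC$,}
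\]
and denote the category of perfect modules over the result by $\cC[M]=\langle e,\cC\rangle$.
\begin{enumerate}
\item[(G1)] Let $\cD=\langle e,\cC\rangle$ be a proper category with $e$ exceptional. Then the functor $\Hom^*(e,-)$ on $\cC$ is corepresented by some $M\in\cC$, and $\cD\cong\cC[M]$. Shifting $M$ does not change $\cC[M]$.
\item[(G2)] An embedding $\iota\colon\cC\to\cC'$ of smooth and proper categories induces an embedding $\cC[M]\to\cC'[\iota M]$. It is extendable if $\iota$ is.
\end{enumerate}
Compositions of extendable embeddings are extendable. Mutations show that the subcategory generated by a part of a full exceptional collection is embedded extendably. Base change along field extensions preserves embeddings and extendability.

\subsection{Realising complexes by posets}\label{cells}
Let $\Pi$ be a finite poset. Let $\Pi^+$ be obtained from $\Pi$ by adding a new least element $0$. We regard functors on $\Pi$ as functors on $\Pi^+$ which vanish at $0$. This embeds $\D_\Q(\Pi)$ into $\D_\Q(\Pi^+)$.

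Let $R$ be a finite poset and let $f\colon R\to\Pi^+$ be monotone. For $p\in\Pi^+$, set $R_p:=\{x\in R\mid f(x)\le p\}$, and write $|R_p|$ for its order complex. The simplicial chains of the $|R_p|$ form a complex $C_f$ of projective functors on $\Pi^+$. Its term in homological degree $j$ is
\begin{equation}\label{Cf}
(C_f)_j=\bigoplus_{x_0<\dots<x_j}\Q_{\ge f(x_j)}\,.
\end{equation}

\begin{lemma}\label{realise}
Let $s\ge2$. Let $M$ be a complex of finitely generated projective functors on $\Pi$ over $\Q$, concentrated in homological degrees $s,\dots,2s-1$. Then there is a monotone map $f\colon R\to\Pi^+$ from a finite poset such that every $|R_p|$ is $(s-1)$-connected and
\[
C_f\cong\Q_{\ge0}\oplus M\quad\text{in $\D_\Q(\Pi^+)$.}
\]
\end{lemma}
\begin{proof}
We use induction on the total number of indecomposable summands of the terms of $M$. For $M=0$, let $R$ be a point mapping to $0$.

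Otherwise, let $m$ be the top degree of $M$, and remove one summand $\Q_{\ge a}$ in this degree. This leaves a subcomplex $M'$, and $M$ is the cone of a morphism $\Q_{\ge a}[m-1]\to M'$. Such a morphism is the same as a class $\zeta\in H_{m-1}(M'(a))$. Let $f'\colon R'\to\Pi^+$ realise $M'$. As $m-1\ge1$, we have $H_{m-1}(M'(a))=H_{m-1}(|R'_a|,\Q)$.

By the rational Hurewicz theorem \cite{KK}, an $(s-1)$-connected space satisfies $\pi_i\otimes\Q\cong H_i(-,\Q)$ for $1\le i\le2s-2$. So a non-zero multiple of $\zeta$ is represented by a map $S^{m-1}\to|R'_a|$. By simplicial approximation, we can assume that this map is simplicial for some triangulation of the sphere. Let $\Sigma$ be the face poset of the triangulation. Sending a face to the largest vertex of its image gives a monotone map $g\colon\Sigma\to R'_a$, which represents the same homotopy class.

We now form the mapping cone of $g$ in posets, using the non-Hausdorff mapping cylinder; compare \cite{Bar}. Let $R:=R'\sqcup\Sigma\sqcup\{c\}$. We keep the orders on $R'$ and $\Sigma$, and add the relations
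\[
c<\sigma\ \text{ for all $\sigma\in\Sigma$}\quad,\quad x<\sigma\ \text{ for $x\in R'$ and $\sigma\in\Sigma$ with $x\le g(\sigma)$.}
\]
Extend $f'$ to $f$ by giving all new elements the value $a$. Then $f$ is monotone.

If $p\not\ge a$, then $R_p=R'_p$. Let $p\ge a$. The map $\sigma\mapsto g(\sigma)\le\sigma$ induces a deformation retraction of $|R'_p\sqcup\Sigma|$ onto $|R'_p|$, and adding $c$ attaches the cone over $|\Sigma|$. Hence, up to homotopy relative to $|R'_p|$, the space $|R_p|$ is obtained by attaching an $m$-cell along $g$. As $m\ge s$, it is again $(s-1)$-connected.

Every chain in $R$ which contains a new element has a new element as its maximum. Thus, $C_f/C_{f'}$ is the tensor product of $\Q_{\ge a}$ with the relative chain complex of $(|R_a|,|R'_a|)$. This is quasi-isomorphic to $\Q_{\ge a}[m]$. The connecting morphism $\Q_{\ge a}[m-1]\to C_{f'}$ is given by the homology class of $g$, which is a non-zero multiple of $\zeta$. Therefore, $C_f\cong\Q_{\ge0}\oplus M$.
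\end{proof}

\subsection{Proof of Proposition \ref{posets} over $\Q$}\label{rational}
\begin{lemma}\label{extQ}
For every $M\in\D_\Q(\Pi)$, there are a finite poset $\Pi'$ and an extendable embedding of $\D_\Q(\Pi)[M]$ into $\D_\Q(\Pi')$.
\end{lemma}
\begin{proof}
The object $M$ is represented by a bounded complex of projectives. After a shift, Lemma \ref{realise} applies and gives $f\colon R\to\Pi^+$. Let $\Pi':=\{o\}\sqcup\Pi\sqcup R$. We keep the orders on $\Pi$ and $R$, and add the relations
\[
o<x\ \text{ for all $x\in R$}\quad,\quad p<x\ \text{ for $p\in\Pi$ and $x\in R$ with $p\le f(x)$.}
\]
There is a monotone map $\Pi'\to\Pi^+$ which sends $o$ to $0$, is the identity on $\Pi$, and equals $f$ on $R$. Pull-back along it gives a functor $\iota\colon\D_\Q(\Pi)\to\D_\Q(\Pi')$. For $p\in\Pi$, it sends the projective $\Q_{\ge p}$ on $\Pi$ to the projective $\Q_{\ge p}$ on $\Pi'$. Hence, $\iota$ is an embedding.

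Let $e$ be the simple functor supported at $o$. Since $o$ is minimal, $e$ is injective and exceptional. There is an exact sequence
\[
0\to\Q_R\to\Q_{\ge o}\to e\to0\,.
\]
For $N\in\D_\Q(\Pi)$, we have $(\iota N)(o)=0$. It follows that $\Hom^*(\iota N,e)=0$ and that $\Hom^*(e,\iota N)\cong\Hom^*(\Q_R[1],\iota N)$.

The functor $\Q_R$ has the projective resolution with the terms $\bigoplus_{x_0<\dots<x_j}\Q_{\ge x_j}$, where the sum runs over the chains in $R$. Indeed, the value of this complex at $x\in R$ is the chain complex of the contractible poset $\{y\in R\mid y\le x\}$. Furthermore, $\Hom(\Q_{\ge x},\iota N)=N(f(x))=\Hom(\Q_{\ge f(x)},N)$. Comparing with \eqref{Cf}, we get natural isomorphisms
\[
\Hom^*(\Q_R,\iota N)\cong\Hom^*(C_f,N)\cong\Hom^*(M,N)\,.
\]
The last step uses $\Hom^*(\Q_{\ge0},N)=N(0)=0$. By (G1), the subcategory $\langle e,\iota\D_\Q(\Pi)\rangle$ is equivalent to $\D_\Q(\Pi)[M]$.

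Finally, $e$ and the $\Q_{\ge x}$ with $x\ne o$ form a full exceptional collection of $\D_\Q(\Pi')$. Our subcategory is generated by a part of it, so the embedding is extendable.
\end{proof}

The case $\Ik=\Q$ of Proposition \ref{posets} follows by induction on the length of the collection, as in \cite{Orl}. For length one, let $\Pi$ be a point. In general, (G1) gives $\langle e_1,\dots,e_m\rangle\cong\cC[M]$ with $\cC=\langle e_2,\dots,e_m\rangle$. By induction, there is an extendable embedding $\iota\colon\cC\to\D_\Q(\Pi)$. Then (G2) and Lemma \ref{extQ} give extendable embeddings
\[
\cC[M]\to\D_\Q(\Pi)[\iota M]\to\D_\Q(\Pi')\,.
\]

\subsection{Proof of Proposition \ref{posets} over $\Qb$}\label{algebraic}
We first encode an algebraic number in an exceptional object of a category defined over $\Q$. Let $\theta\in\Qb$ have degree $d\ge2$, let $\varphi(x,z)$ be its homogenised minimal polynomial, and set $\Gamma:=\Q[x,z]/(\varphi)$. Evaluation at $(\theta,1)$ gives maps $\Gamma_j\to\Q(\theta)$. They are injective for all $j$ and bijective for $j\ge d-1$.

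Fix $m\ge1$. Let $\cL$ be the abelian category of finite-dimensional graded $\Gamma$-modules concentrated in degrees $0,\dots,md$. Its indecomposable projectives are the truncations $L_i:=\Gamma(-i)_{\le md}$ for $0\le i\le md$, and $\Hom(L_i,N)=N_i$. The sequence $L_{md},\dots,L_0$ is a full strong exceptional collection in $\D^b(\cL)$. Over $\Qb$, write $\varphi=\ell\psi$ with $\ell=x-\theta z$, and set
\[
e_\theta:=\bigl(\Gamma_{\Qb}/(\ell)\bigr)_{\le md}\,.
\]
This module is one-dimensional in each of the degrees $0,\dots,md$.

\begin{lemma}\label{etheta}
The object $e_\theta\in\D^b(\cL)_{\Qb}$ is exceptional.
\end{lemma}
\begin{proof}
The module $\Gamma_{\Qb}/(\ell)$ has the periodic free resolution whose differentials are alternately $\ell$ and $\psi$. Truncation is exact, so we get the projective resolution
\[
0\to L_{md}\xrightarrow{\psi}L_{(m-1)d+1}\xrightarrow{\ell}\dots\xrightarrow{\ell}L_d\xrightarrow{\psi}L_1\xrightarrow{\ell}L_0\to e_\theta\to0\,.
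\]
Applying $\Hom(-,e_\theta)$ gives a complex with the term $\Qb$ in each of the degrees $0,\dots,2m$. The differentials starting in even degrees vanish. Those starting in odd degrees are given by $\psi(\theta,1)$, which is non-zero because $\theta$ is a simple root. Only the term in degree zero survives.
\end{proof}

\begin{lemma}\label{extQb}
For every $M\in\D_{\Qb}(\Pi)$, there is a finite poset $\Pi'$ such that $\D_{\Qb}(\Pi)[M]$ embeds into $\D_{\Qb}(\Pi')$.
\end{lemma}
\begin{proof}
After a shift, $M$ is a complex in cohomological degrees $0,\dots,m$ with terms $\Qb\otimes W^j$, where the $W^j$ are projective functors over $\Q$. Its differentials are elements
\[
\partial^j\in\Q(\theta)\otimes\Hom(W^j,W^{j+1})
\]
for some $\theta$, which we may take to be of degree $d\ge2$. Using $\Gamma_d\cong\Q(\theta)$, we lift them to elements $\tilde\partial^j\in\Gamma_d\otimes\Hom(W^j,W^{j+1})$. Since $\Gamma_{2d}\to\Q(\theta)$ is injective, we have $\tilde\partial^{j+1}\tilde\partial^j=0$. Hence,
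\[
\Phi(N):=\bigl(N_0\otimes W^0\xrightarrow{\tilde\partial^0}N_d\otimes W^1\xrightarrow{\tilde\partial^1}\dots\to N_{md}\otimes W^m\bigr)
\]
defines an exact functor from $\cL$ to complexes of projective functors on $\Pi$. It is defined over $\Q$, and its base change satisfies $\Phi(e_\theta)\cong M$.

Let $B$ be the dg category over $\Q$ with the objects $L_i$ and $\Q_{\ge p}$. Among the $L_i$, and among the $\Q_{\ge p}$, we keep the given morphisms. In addition, we set
\[
B(L_i,\Q_{\ge p}):=\Hom^\bullet(\Phi(L_i),\Q_{\ge p})\quad,\quad B(\Q_{\ge p},L_i):=0\,.
\]
Then $\Perf(B)=\langle\D^b(\cL),\D_\Q(\Pi)\rangle$ is proper and has a full exceptional collection over $\Q$. By Section \ref{rational}, it embeds into some $\D_\Q(\Pi')$.

In the base change $\Perf(B)_{\Qb}$, the object $e_\theta$ is exceptional by Lemma \ref{etheta}. Since $\Phi$ is exact, every $N\in\D_{\Qb}(\Pi)$ satisfies
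\[
\Hom^*(e_\theta,N)\cong\Hom^*(\Phi(e_\theta),N)\cong\Hom^*(M,N)\quad,\quad\Hom^*(N,e_\theta)=0\,.
\]
By (G1), we get $\D_{\Qb}(\Pi)[M]\cong\langle e_\theta,\D_{\Qb}(\Pi)\rangle\subset\Perf(B)_{\Qb}$, and this embeds into $\D_{\Qb}(\Pi')$.
\end{proof}

The induction at the end of Section \ref{rational}, with Lemma \ref{extQb} in place of Lemma \ref{extQ}, proves Proposition \ref{posets} over $\Qb$.

\subsection{Proofs of Theorems \ref{main} and \ref{class}}\label{mainproof}
We use the following two results.

\begin{theorem}[Efimov \cite{Efi}]\label{efimov}
Let $\cA$ be a homotopically finitely presented dg category over a field, with decomposable diagonal. Then $\cA$ is Morita equivalent to a dg quotient of a proper category with a full exceptional collection.
\end{theorem}

\begin{theorem}[Belmans--Okawa--Ricolfi \cite{BOR}]\label{rigid}
Let $\mathcal X\to U$ be a smooth projective morphism to an excellent $\Q$-scheme. There is an algebraic space, \'etale over $U$, whose points with values in an affine $U$-scheme $U'$ are the $U'$-linear semiorthogonal decompositions of $\Perf(\mathcal X_{U'})$ of length two.
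\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\cA\cong(\cA_0)_\C$ with $\cA_0$ smooth and proper over $\Qb$. The functor $\K_0$ commutes with filtered colimits. So the decomposition of the diagonal of $\cA$ already holds over a finitely generated $\Qb$-subalgebra of $\C$. Specialising to a $\Qb$-point of this algebra shows that $\cA_0$ has decomposable diagonal.

Smooth and proper categories are homotopically finitely presented \cite{TV}. By Theorem \ref{efimov}, $\cA_0$ is Morita equivalent to a quotient of a proper category $\cE$ over $\Qb$ with a full exceptional collection. Restriction of modules along a quotient functor is fully faithful. As $\cA_0$ is proper, it sends perfect $\cA_0$-modules to $\cE$-modules with finite-dimensional cohomology. These are perfect because $\cE$ is smooth. Thus, $\cA_0$ embeds into $\cE$.

By Proposition \ref{posets}, $\cE$ embeds into some $\D_{\Qb}(\Pi)$. Hence, $\cA$ embeds into $\D_\C(\Pi)$. By Proposition \ref{cube}, $\D_\C(\Pi)$ embeds into $\D_{\sym_n}(X^n)$ for all large $n$.
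\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The surface $S$ has a pure pair. So (3)$\Rightarrow$(2) follows from Theorem \ref{main} and the derived McKay correspondence. The implication (2)$\Rightarrow$(1) is trivial.

Assume (1), and let $S_0$ be a model of $S$ over $\Qb$. An algebraic space which is \'etale over $\operatorname{Spec}\Qb$ is a disjoint union of points. Hence, by Theorem \ref{rigid}, the admissible subcategory $\cA\subset\D(S^{[n]})$ is the base change of an admissible subcategory of $\D(S_0^{[n]})$. So $\cA$ is defined over $\Qb$.

The category $\D(S^{[n]})$ has a full exceptional collection; see \cite{Kos}. Its diagonal bimodule is therefore an iterated extension of external products of perfect modules. The restriction of this bimodule to $\cA$ is the diagonal of $\cA$. The restrictions of the perfect modules are perfect, since $\cA$ is smooth and $\D(S^{[n]})$ is proper. Thus, $\cA$ has decomposable diagonal.
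\end{proof}

\subsection{Proofs of the corollaries}\label{corproof}
\begin{proof}[Proof of Corollary \ref{varieties}]
The first assertion is a special case of Theorem \ref{class}. For the second, note that $\bigoplus_{i}H^0(Y,\omega_Y^i)$ is the algebra of bimodule morphisms from the diagonal to the powers of the shifted Serre bimodule. Its formation commutes with field extensions. So, if $\D(Y)$ is defined over $\Qb$, then so are the canonical and the anticanonical ring of $Y$. If $\omega_Y$ is ample or anti-ample, it follows that $Y$ is defined over $\Qb$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{phantom}]
Let $Y$ be the blow-up of $\IP^2$ in ten general points. By \cite{Krah}, there is a decomposition $\D(Y)=\langle\cP,E_1,\dots,E_{13}\rangle$ where the $E_i$ are line bundles and $\cP$ is a phantom. The only conditions on the points are finitely many vanishings of cohomology groups, and these are Zariski open. Hence, we can choose the points to be rational. By the blow-up formula, $Y$ then has a full exceptional collection over $\Q$. Propositions \ref{posets} and \ref{cube} give embeddings
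\begin{equation}\label{chain}
\D(Y)\to\D_\C(\Pi)\to\D_{\sym_n}(X^n)\quad\text{for all large $n$.}
\end{equation}
The first of them is extendable. The image of $\cP$ is a phantom.

Now let $X=S$ be a rational surface. Choose the pure pair as a part of a full exceptional collection $(F_1,\dots,F_l)$. By \cite{Kos}, the category $\D_{\sym_n}(S^n)$ has a full exceptional collection consisting of the objects
\[
\Inf_{\sym_{n_1}\times\dots\times\sym_{n_l}}^{\sym_n}\Bigl((F_1^{\boxtimes n_1}\otimes U_1)\boxtimes\dots\boxtimes(F_l^{\boxtimes n_l}\otimes U_l)\Bigr)\,,
\]
where $n_1+\dots+n_l=n$ and $U_i$ is an irreducible representation of $\sym_{n_i}$. The $T_\lambda$ are among them. So the second embedding in \eqref{chain} is extendable too. Therefore, $\D(S^{[n]})$ has a semiorthogonal decomposition into $\cP$ and an exceptional collection. This collection is not full because $\cP\ne0$. Its length is $\operatorname{rk}\K_0(S^{[n]})$ because $\K_0(\cP)=0$.
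\end{proof}

\section{Further remarks}\label{further}
\subsection{Enriques surfaces}
In Theorem \ref{main}, the pure pair cannot be replaced by an arbitrary exceptional pair. Let $S$ be a general Enriques surface. Then $S$ and its Hilbert schemes carry long exceptional collections; see \cite{KS}. However, $S^{[n]}$ has even dimension and torsion canonical bundle, so its Euler form is symmetric. Every exceptional pair $(A,B)$ on $S^{[n]}$ therefore satisfies $\chi(A,B)=\chi(B,A)=0$. Thus, not even $\D(\IP^1)$ embeds into any $\D(S^{[n]})$.

\subsection{The Galois action}
For $X=\IP^2$, the constructions of Sections \ref{skewproof} and \ref{cubeproof} work over $\Q$. The kernel of the derived McKay correspondence is defined over $\Q$ too. By Section \ref{rational}, the category $\D^b(\cL)$ of Section \ref{algebraic} therefore embeds into $\D((\IP^2_\Q)^{[n]})$ for large $n$. An element $\sigma\in\Gal(\Qb/\Q)$ sends $e_\theta$ to $e_{\sigma\theta}$, and the module $e_\theta$ determines $\theta$. Hence, every number field is the fixed field of the stabiliser of an exceptional object on some $(\IP^2_{\Qb})^{[n]}$. In particular, $\Gal(\Qb/\Q)$ acts faithfully on the set of isomorphism classes of exceptional objects on these Hilbert schemes.

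\subsection{Open problems}
What is the smallest $n$ such that $\D((\IP^2)^{[n]})$ contains a phantom? It is at least two by \cite{Pir}. The values which our proof could give depend on repeated simplicial approximation.

If a rational surface $S$ is not defined over $\Qb$, then Theorem \ref{main} still applies, but $\D(S^{[n]})$ has further components which remember the moduli of $S$. We do not know whether every category with decomposable diagonal embeds into $\D(S^{[n]})$ for a suitable rational surface $S$.

Finally, we do not know whether Theorem \ref{main} holds for all exceptional pairs with $\chi(E,F)\ne0$. If $V$ has both an even and an odd part, then $S_{\lambda/\mu}V$ is never one-dimensional for $\lambda\ne\mu$, so a different construction would be needed.

\end{document}
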